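\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pl}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\mc}{\mathcal}
\newcommand{\bbar}{\overline}
\newcommand{\til}{\widetilde}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Scattering Rigidity of Asymptotically Conic Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a non-trapping asymptotically conic surface without conjugate points is determined up to isometry by the scattering map of its geodesic flow, among all asymptotically conic surfaces with the same boundary metric. For this class of surfaces, this solves the nonlinear inverse problem introduced by Guillarmou, Lassas and Tzou. No lengths are measured, and no condition is imposed on the sign of the curvature or on the cone angle.
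\end{abstract}
\maketitle

\section{Introduction}

An oriented line in the Euclidean plane is specified by its direction and its angular momentum, and both can be read off at either end of the line. For a curved metric the readings at the two ends of a geodesic differ. The map relating them is the classical scattering map, and the inverse problem is to recover the metric from it. The compact counterpart is the boundary or scattering rigidity problem, solved for simple surfaces by Pestov and Uhlmann \cite{PU}; see also Wen \cite{We}.

Here all measurements are made at infinity. A Riemannian surface $(M,g)$ is \emph{asymptotically conic} if $M$ is the interior of a compact connected surface with boundary $\bbar M$ and, in a collar $[0,\rho_0)_\rho\times\pl\bbar M$,
\begin{equation}\label{normalform}
g=\frac{d\rho^2}{\rho^4}+\frac{h_\rho}{\rho^2},
\end{equation}
where $h_\rho$ is a smooth family of metrics on $\pl\bbar M$. Such a normal form is fixed for each metric. We call $h_0$ the \emph{boundary metric} and its length $L$ the \emph{cone angle}. The metric is \emph{non-trapping} if both ends of every geodesic tend to $\pl\bbar M$.

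Let $y$ be an arclength coordinate for $h_0$ and $\eta$ the dual momentum. If a unit speed geodesic tends to $\pl\bbar M$ as $t\to\pm\infty$, then $(y,\eta)$ has a limit $(y_\pm,\eta_\pm)\in T^*\pl\bbar M$. Each $(y_-,\eta_-)$ comes from exactly one geodesic. Following \cite{GLT}, the \emph{scattering map} is
\[
S_g(y_-,\eta_-)=(y_+,\eta_+),
\]
defined whenever that geodesic returns to infinity.

\begin{theorem}\label{main}
Let $(M,g)$ and $(M',g')$ be asymptotically conic surfaces with the same boundary and the same boundary metric. Assume that $g$ is non-trapping and has no conjugate points. If $S_{g'}=S_g$ on $T^*\pl\bbar M$, then there is a smooth diffeomorphism $\iota:\bbar M\to\bbar{M'}$, equal to the identity on the boundary, such that $\iota^*g'=g$.
\end{theorem}

The surfaces $(M,g)$ covered are exactly the asymptotically conic planes without conjugate points. They include all those of non-positive curvature, as well as examples whose curvature changes sign \cite[\S2.3]{GLT}. Equality of the boundary metrics is automatic when $L/\pi$ is irrational (Remark \ref{irrational}). Nothing is assumed about the topology or the dynamics of $g'$, because the hypotheses on $g$ can be read from the data:

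\begin{theorem}\label{twist}
Let $(M,g)$ be an asymptotically conic surface such that $S_g$ is defined on all of $T^*\pl\bbar M$. Then $g$ is non-trapping and $\bbar M$ is a disc. Moreover, $g$ has no conjugate points if and only if
\begin{equation}\label{twistcond}
\frac{\pl y_+}{\pl\eta_-}\leq0\ \text{ everywhere},\qquad \frac{\pl\eta_+}{\pl\eta_-}>0\ \text{ wherever }\frac{\pl y_+}{\pl\eta_-}=0 .
\end{equation}
\end{theorem}

Guillarmou, Lassas and Tzou \cite{GLT} introduced this inverse problem, with the renormalized lengths of geodesics as additional data. They proved injectivity results for its linearization, the X-ray transform, and a deformation rigidity theorem under curvature assumptions on $g$ and $h_0$. The linear theory has also been developed by Lehtonen--Railo--Salo \cite{LRS} and, in higher dimensions, by Vasy--Zachos \cite{VZ} and Jia--Vasy \cite{JV}. For asymptotically hyperbolic metrics there is the work \cite{GGSU}, and Lefeuvre \cite{Le} proved global rigidity for negatively curved surfaces. We know of no earlier global uniqueness theorem for non-flat asymptotically conic surfaces.

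The recent preprint \cite{Loc} proves scattering rigidity for all compact non-trapping surfaces with strictly convex boundary. To reduce Theorem \ref{main} to a compact problem, one would first have to identify the two metrics near infinity, and the geodesics staying near infinity do not suffice for this. Consider, for $m\in\mathbb N$, the Liouville end
\[
(\cosh^2\xi-B(\vartheta))(d\xi^2+d\vartheta^2),\qquad \xi\geq1,\quad \vartheta\in\R/2\pi m\Z,
\]
where $B(t+a\cos^2t)=\cos^2t$ and $a$ is small. It is flat only for $a=0$. The function $B$ is $\pi$-periodic and its distribution does not depend on $a$. Separation of variables therefore gives $S_g(y,\eta)=(y\pm\pi,\eta)$ for all large $\pm\eta$, whatever the value of $a$. Thus even the Taylor series of $g$ at infinity has to be recovered by a global argument.

The proof has three steps. We first construct a first integral $W$ of the geodesic flow of $g$ which is holomorphic in the fibers and whose fiberwise mean is the uniformizing coordinate $z:M\to\C$. Next we use $S_g=S_{g'}$ to regard $W$ as a first integral for $g'$, and show that its mean is still holomorphic. This gives a conformal map $M\to M'$ at bounded distance from the identity near infinity. Finally, a comparison of lengths shows that this map is an isometry.

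The use of fiberwise holomorphic first integrals goes back to \cite{PU}. The duality argument producing invariant distributions is due to Paternain--Salo--Uhlmann \cite{PSU}. Their wavefront sets and their transport by conjugacies were studied on closed surfaces by Guillarmou--Lefeuvre--Paternain \cite{GLP}; see also \cite{BLP}. The last step adapts the conformal rigidity argument of Mukhometov \cite{Mu}, in the form given by Croke \cite{Cr}. The new points are the construction of $W$ with sharp growth (Proposition \ref{existence}), and the fact that, although $W$ is only a distribution, the transport changes its non-positive Fourier modes by a \emph{symbol of negative order} (Proposition \ref{comparison}).

The method is two-dimensional. It does not treat a metric $g$ with trapped geodesics or with conjugate points, and the latter occur on every non-flat plane with $L\leq2\pi$; see Proposition \ref{BE} and \cite{GMT}.

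\section{Geometric Preliminaries}

\subsection{Geodesics in the end}
Set $r=1/\rho$. On the \emph{end} $\{r\geq R_0\}$, with $R_0$ large,
\begin{equation}\label{end}
g=dr^2+G^2dy^2,\qquad G=rH(\rho,y)=r+b(y)+\mc O(1/r),
\end{equation}
where $H$ is smooth up to $\rho=0$ and $H(0,y)=1$. The curvature is $K=-\pl_r^2G/G=\mc O(r^{-4})$. We extend $r$ to a positive smooth function which is less than $R_0$ off the end.

A unit vector over the end is written $\cos\psi\,\pl_r+G^{-1}\sin\psi\,\pl_y$, so that $\eta=G\sin\psi$. We write $f\in S^m$ if $(r\pl_r)^i\pl_y^j\pl_\psi^kf=\mc O(r^m)$ on the end for all $i,j,k$. The geodesic equations are
\begin{equation}\label{flow}
\dot r=\cos\psi,\qquad \dot y=\frac{\sin\psi}{G},\qquad \dot\psi=-\frac{\pl_rG}{G}\sin\psi,\qquad \dot\eta=\frac{\pl_yG}{G}\sin^2\psi .
\end{equation}
In particular $r$ is convex along geodesics in the end.

Let $X$ be the geodesic vector field on $SM$ and $\varphi_t$ its flow. By \eqref{flow}, on each of the sets $\{\pm\cos\psi>0\}$ the field $r^2X$ is smooth up to $\rho=0$ in the coordinates $(\rho,y,\eta)$, and transverse to $\rho=0$; see \cite[\S2.4]{GLT}. Hence, along the ends of a geodesic, $y$ and $\eta$ are smooth functions of $(\rho,y_\pm,\eta_\pm)$, with
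\begin{equation}\label{ends}
y=y_\pm\mp\rho\,\eta_\pm+\mc O(\rho^2),\qquad \eta=\eta_\pm+\mc O(\rho^2).
\end{equation}

\begin{lemma}\label{momentum}
On the set of unit vectors tangent to non-trapped geodesics, $|\eta_-|=r|\sin\psi|+\mc O(1)$ over the end, and $\eta_-=\mc O(1)$ off the end.
\end{lemma}
\begin{proof}
By \eqref{flow}, $|\dot\eta|\leq C|\dot\psi|$, and $\psi$ is monotone with total variation at most $\pi$ on each arc contained in the end. So $\eta$ varies by $\mc O(1)$ on such an arc. A non-trapped geodesic either stays in the end, or meets it in two arcs reaching $r=R_0$, where $\eta$ is bounded. Finally $\eta=r\sin\psi+\mc O(1)$.
\end{proof}

If $g$ is non-trapping, we identify the space $\mc G$ of oriented geodesics with $T^*\pl\bbar M$ through $(y_-,\eta_-)$. The projection $\pi_g:SM\to\mc G$ is then a submersion whose fibers are the orbits. The Liouville measure is
\begin{equation}\label{santalo}
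d\mu=dt\,dy_-d\eta_-=dt\,dy_+d\eta_+ .
\end{equation}

\subsection{Rescaled dynamics}\label{rescaled}
Let $\delta_\eps(r,y,\psi)=(r/\eps,y,\psi)$. The metric
\[
g_\eps=\eps^2\delta_\eps^*g=dr^2+r^2H(\eps\rho,y)^2dy^2
\]
depends smoothly on $\eps\geq0$ on any region $\{r\geq r_0\}$ with $r_0>0$, and $g_0$ is the exact cone. The scaling preserves $y_\pm$ and multiplies $\eta_\pm$ by $\eps$. The field $r^2X_\eps$ is smooth in $\eps$ up to $\rho=0$. Consequently, the limits of a half-geodesic depend smoothly on $\eps$ and on the initial vector, as long as the corresponding half-geodesic of $g_0$ avoids $r=0$. For $g_0$ one has $\eta_\pm=r\sin\psi$ and $y_+=y_-\pm\pi$, with the sign of $\eta$.

\begin{lemma}\label{matching}
Let $g,g'$ have the same boundary metric, and set
\[
U_\pm=\{1/4\leq r\leq4,\ \pm\cos\psi\geq-1/2\}.
\]
For small $\eps\geq0$ there are local diffeomorphisms $\Phi^\pm_\eps$ of $(r,y,\psi)$-space, defined near $U_\pm$ and smooth in $\eps$, with $\Phi_0^\pm={\rm Id}$ and the following property. The $g_\eps$-geodesic through $\Phi_\eps^\pm(v)$ and the $g'_\eps$-geodesic through $v$ have the same limit $(y_\pm,\eta_\pm)$.
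\end{lemma}
\begin{proof}
The forward, respectively backward, $g_0$-geodesics from $U_\pm$ avoid $r=0$. Let $\tau_\pm$ be the time taken by the flow of $r^2X_\eps$ to reach $\rho=0$. By transversality, $\Theta_\eps^\pm=(y_\pm,\eta_\pm,\tau_\pm)$ is a flow box chart near $U_\pm$, smooth in $\eps$. Since $g_0=g_0'$, we can take $\Phi_\eps^\pm=(\Theta_\eps^\pm)^{-1}\circ\Theta'^\pm_\eps$.
\end{proof}

We shall also compare $g$ with the flat metric $g^\flat=dr^2+(r+b(y))^2dy^2$ on the end. Put $s=r\sin\psi$.

\begin{lemma}\label{flatcomp}
Let $P$ be large and use the coordinates $(s,y,\psi)$ on $\{s\geq P\}$. Then $y_-$ and $\eta_-/s$ extend to smooth functions of $(1/s,y,\psi)\in[0,1/P]\times\pl\bbar M\times[0,\pi]$, and $\eta_-/s=1$ at $1/s=0$. They differ from the corresponding functions for $g^\flat$ by $s^{-2}$ times a smooth function. The same holds on $\{s\leq-P\}$, with $\psi\in[-\pi,0]$.
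\end{lemma}
\begin{proof}
Rescale with $\eps=1/s$. The initial vector then has $\rho=\sin\psi$ and $\eta=H(\eps\sin\psi,y)$. It is thus smooth in $(\eps,y,\psi)$ up to $\psi=0,\pi$, and its $g_0$-geodesic stays in $\{r\geq1\}$. The initial points and the fields $r^2X_\eps$ for $g$ and for $g^\flat$ agree up to $\mc O(\eps^2)$.
\end{proof}

\subsection{Conjugate points and the scattering map}

\begin{proof}[Proof of Theorem \ref{twist}]
Let $\mc N\subset SM$ be the union of the orbits coming from infinity. It is open by transversality, and by assumption its orbits are non-trapped. If $v_j\in\mc N$ converge, their incoming limits are bounded by Lemma \ref{momentum}, so we may assume that these converge too. The limiting geodesic is non-trapped, so nearby geodesics spend a bounded time in any compact set. Hence $\lim v_j\in\mc N$. As $SM$ is connected, $g$ is non-trapping. The sets $\{r\leq R\}$ are convex and contain no closed geodesic, so they are simply connected. Thus $\bbar M$ is a disc. We orient it by $(\pl_r,\pl_y)$.

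Let $J(t)$ be the normal component of the Jacobi field obtained by varying $\eta_-$. It solves $J''+KJ=0$, and on the ends $J=G\cos\psi\;\pl y/\pl\eta_-$, with the derivative taken at fixed $\rho$. By \eqref{ends}, $J\to-1$ as $t\to-\infty$, while
\begin{equation}\label{Jout}
\frac{J}{G\cos\psi}=\frac{\pl y_+}{\pl\eta_-}-\rho\,\frac{\pl\eta_+}{\pl\eta_-}+\mc O(\rho^2)\qquad\text{as }t\to+\infty .
\end{equation}
If $J$ has no zero, the geodesic has no conjugate points by Sturm's theorem. Conversely, since $\int_{-\infty}J^{-2}dt=\infty$, $J$ is the limit as $T\to\infty$ of suitable multiples of $J(t)\int_{-T}^tJ^{-2}$, a solution vanishing at $-T$. So a zero of $J$, being simple, produces conjugate points.

If there are no conjugate points, then $J<0$. This gives \eqref{twistcond} by \eqref{Jout}, because the two derivatives cannot vanish together.

Now assume \eqref{twistcond}. By \eqref{Jout}, $J<0$ near both ends, locally uniformly in the geodesic. The number of zeros of $J$ is therefore even and locally constant on the connected space $\mc G$. Let $|\eta_-|$ be large, and take $t=0$ at the minimum of $r$. Then $r\geq c(|\eta_-|+|t|)$, so $\int|tK|\,dt=\mc O(\eta_-^{-2})$. It follows that $J$ is close to $-1$ for $t\leq0$, and vanishes at most once for $t\geq0$. The number of zeros is thus $0$.
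\end{proof}

Bangert and Emmerich \cite[Theorem 1]{BE} proved that a complete plane without conjugate points satisfies $\liminf_{R\to\infty}{\rm Area}\,B(p,R)/(\pi R^2)\geq1$, with equality only if it is flat. In our case the limit is $L/2\pi$, which gives

\begin{proposition}\label{BE}
An asymptotically conic plane without conjugate points has $L\geq2\pi$, and it is flat if $L=2\pi$.
\end{proposition}

\begin{remark}\label{irrational}
Suppose in Theorem \ref{main} that the boundary metrics $h_0,h_0'$ are not known to agree. Condition \eqref{twistcond} does not depend on the coordinate $y$, so $L,L'\geq2\pi$. Letting $\eta_-\to+\infty$ shows that the translations by $\pi$ for $h_0$ and for $h_0'$ are the same map of the circle. Comparing rotation numbers gives $L=L'$. If $L/\pi$ is irrational, this map is uniquely ergodic, hence $h_0=h_0'$.
\end{remark}

\subsection{Fourier modes and the Pestov identity}
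We recall some standard facts from \cite{PSUbook}. Let $V$ generate the rotations of the fibers of $SM$, so that $V=\pl_\psi$ on the end. With $X_\perp=[X,V]$, the fields $X,X_\perp,V$ form a frame, and $[X,X_\perp]=-KV$. A distribution on $SM$ decomposes as $u=\sum_ku_k$ with $Vu_k=iku_k$. One has $X=X_++X_-$, where $X_\pm$ shifts $k$ by $\pm1$. A function $h$ on $M$ is holomorphic if and only if $X_-h=0$. We write $\Pi_{\leq0}u=\sum_{k\leq0}u_k$.

For $u\in C_c^\infty(SM)$, the Pestov identity reads
\begin{equation}\label{pestov}
\|VXu\|^2=Q(Vu)+\|Xu\|^2,\qquad Q(u):=\|Xu\|^2-\langle Ku,u\rangle .
\end{equation}
If $g$ is non-trapping without conjugate points, then $Q\geq0$. Indeed, by \eqref{santalo}, $Q$ is an integral of index forms.

\section{A holomorphic first integral}

In this section $g$ is non-trapping without conjugate points, and
\[
\beta:=L/2\pi>1 .
\]

\subsection{The flat model}
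Lift $y$ to $\R$ and let $c'(y)=ib(y)e^{iy}$. Then $\zeta=re^{iy}+c(y)$ satisfies $g^\flat=|d\zeta|^2$. There is a constant $d_0$ such that $c(y+L)=e^{iL}c(y)+d_0$. If $e^{iL}\neq1$, we choose the constant of integration so that $d_0=0$.

The unit vector with angle $\psi$ has direction $\nu=e^{i(y+\psi)}$ in the $\zeta$-plane. The quantities $\nu$ and $\zeta-\nu^2\bar\zeta$ are constant along the geodesics of $g^\flat$. The second one is the mirror image of the origin in the geodesic. It runs over a circle centered at $\zeta$ as $\nu$ varies, which is the source of the mean value property used below. To obtain a single-valued function we solve
\begin{equation}\label{ell}
e^\ell+\frac{d_0-\nu^2\bar d_0}{iL}\,\ell=\zeta-\nu^2\bar\zeta .
\end{equation}
With $\ell=iy+m$, $\sigma=e^{2i\psi}$ and $\til c=c-d_0y/L$, this equation becomes
\[
e^m=r(1-\sigma)+\big(e^{-iy}\til c-\sigma e^{iy}\bar{\til c}\big)+\frac{im}{L}\big(e^{-iy}d_0-\sigma e^{iy}\bar d_0\big).
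\]
Its coefficients are $L$-periodic in $y$. Let $|\sigma|\leq1$ and let $r|1-\sigma|$ be large. By the contraction principle, there is a unique solution with $|m-\log(r(1-\sigma))|\leq1$. It is a smooth function of $(r(1-\sigma),\sigma,y)$, holomorphic in the first two variables. We set
\[
\mc Z(r,y,\sigma)=e^{(iy+m)/\beta},\qquad Z=\mc Z|_{\sigma=0} .
\]
These functions are $L$-periodic in $y$. Differentiating the equation gives the symbol estimates in the following two properties.
\begin{itemize}
\item[(a)] By \eqref{ell} with $\nu=0$, $Z$ is holomorphic for $g^\flat$. It lies in $r^{1/\beta}e^{iy/\beta}(1+S^{-1/2})$, so it maps a neighborhood of infinity in $M$ diffeomorphically onto one in $\C$.
\item[(b)] For $|\sigma|=1$, $\mc Z$ is constant along the $g^\flat$-geodesics with $|\eta_-|$ large. At the incoming end, $\sigma\to1$ and $r(1-\sigma)\to2i\eta_-$. Hence, as a function of $(y_-,\eta_-)$, $\mc Z$ is a symbol of order $1/\beta$ in $\eta_-$, with $|\mc Z|\geq c|\eta_-|^{1/\beta}$.
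\end{itemize}

\subsection{The uniformizing coordinate}
We shall use twice the following fact. Let $f$ be continuous near $0\in\C$, and let $a>0$ be a non-integer. Then
\begin{equation}\label{dbar}
\bar\pl f=\mc O(|\xi|^a)\quad\Longrightarrow\quad f=p(\xi)+\mc O(|\xi|^{a+1})
\end{equation}
for a holomorphic polynomial $p$. To see this, subtract from $f$ the Cauchy transform of $\bar\pl f$ with kernel $(\xi/\omega)^{\lfloor a\rfloor+2}/(\pi(\xi-\omega))$. The transform is $\mc O(|\xi|^{a+1})$ and the difference is holomorphic.

\begin{lemma}\label{unif}
There are a biholomorphism $z:(M,g)\to\C$, a finite sum $q(Z)=Z+\sum_{j\geq0}c_jZ^{-j}$ and $\kappa>0$ such that $z=q(Z)+\mc O(r^{-1-\kappa})$.
\end{lemma}
\begin{proof}
Since $G/(r+b)-1\in S^{-2}$, the Beltrami coefficient of $g$ in the coordinate $\xi=1/Z$ is $\mc O(|\xi|^{2\beta})$, and it extends to a Lipschitz function across $\xi=0$. By the Korn--Lichtenstein theorem \cite[Ch.~15]{AIM}, the conformal structure extends to the sphere $M\cup\{\infty\}$, with holomorphic charts that are $C^1$ diffeomorphisms in $\xi$. Uniformization gives $z$, and we can normalize $f=1/z$ so that $f=\xi+o(|\xi|)$. Then $\bar\pl f=\mc O(|\xi|^{2\beta})$. Apply \eqref{dbar} with a non-integer $a\in(\beta+1,2\beta)$. This gives $z=q(Z)+\mc O(|Z|^{1-a})$, and $(a-1)/\beta>1$.
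\end{proof}

\subsection{An approximate solution}

\begin{lemma}\label{approx}
There is $w\in C^\infty(\mc G)$, with $|w|\leq C(1+|\eta_-|)^{1/\beta}$, such that $(\pi_g^*w)_0-z\in L^2(M)$.
\end{lemma}
\begin{proof}
Let $F(y_-,\eta_-)$ be the function $q(\mc Z)$ expressed as in (b). Choose $w^0\in C^\infty(\mc G)$ equal to $F$ for large $|\eta_-|$, and put $W^0=\pi_g^*w^0$. We first show that
\begin{equation}\label{mean}
\int_0^{2\pi}W^0\,d\psi=2\pi q(Z)+\frac{n(y)}{r}+\mc O(r^{1/\beta-2})
\end{equation}
for some $n\in C^\infty(\pl\bbar M)$. Fix $P$ large and recall that $s=r\sin\psi$. The integral is the sum of the following three terms.

\emph{The integral of $W^0$ over $|s|\leq P$.} It consists of two arcs, near $\psi=0$ and $\psi=\pi$. On each of them $W^0$ is a smooth function of $(\rho,y,s)$ up to $\rho=0$, and $d\psi=\pm\rho(1+\mc O(\rho^2))ds$. So this term is $n_1(y)/r+\mc O(r^{-2})$, with $n_1$ smooth.

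\emph{The integral of $q(\mc Z)$ over $|s|\geq P$.} The function $q(\mc Z)$ is holomorphic and $2\pi$-periodic in $\psi$ on $\{{\rm Im}\,\psi>0,\ |r\sin\psi|>P\}$. It tends to $q(Z)$ as ${\rm Im}\,\psi\to\infty$. By Cauchy's theorem, the term equals $2\pi q(Z)$ minus the integrals over the two half-circles $|s|=P$. On these, $r(1-\sigma)=-2ie^{i\psi}s$, so $q(\mc Z)$ is smooth in $(\rho,y,s)$. As before, they contribute $n_2(y)/r+\mc O(r^{-2})$.

\emph{The integral of $D=W^0-q(\mc Z)$ over $|s|\geq P$.} Here $D$ is the difference of the values of $F$ at the incoming limits for $g$ and for $g^\flat$. By Lemma \ref{flatcomp}, $D(s,y,\psi)$ and all its derivatives in $(y,\psi)$ are $\mc O(|s|^{1/\beta-2})$. The range $|\sin\psi|\geq1/2$ contributes $\mc O(r^{1/\beta-2})$. Of the four remaining arcs, the one with $0<\psi<\pi/6$ contributes
\[
\frac1r\int_P^{r/2}D(s,y,\psi)\frac{ds}{\cos\psi}=\frac1r\int_P^\infty D(s,y,0)\,ds+\mc O(r^{1/\beta-2}),
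\]
because $\psi=\mc O(s/r)$ and $\beta>1$. The last integral is smooth in $y$. The other three arcs are treated in the same way, and \eqref{mean} follows.

It remains to cancel $n(y)/r$, which is not in $L^2$. For $w^1\in C_c^\infty(\mc G)$, the computation of the first term gives
\[
\int_0^{2\pi}\pi_g^*w^1\,d\psi=\frac{n_-(y)+n_+(y)}{r}+\mc O(r^{-2}),
\]
where, by \eqref{santalo}, $n_\pm\,dy$ is the push-forward of $w^1dy_-d\eta_-$ under $y_\pm$. We claim that every smooth function is of the form $n_-+n_+$.

Fix $y_-$. As $\eta_-\to\pm\infty$, $y_+$ tends to $y_-\pm\pi$, and these two points are distinct since $L>2\pi$. So $\pl y_+/\pl\eta_-\neq0$ at some point over $y_-$, and $(y_-,y_+)$ are coordinates near that point. Take
\[
w^1dy_-d\eta_-=a_1(y_-)a_2(y_+)\,dy_-dy_+,\qquad \int a_1=0,\quad \int a_2=1,
\]
with $a_1,a_2$ of small support. Then $n_-=a_1$ and $n_+=0$. Every smooth function of mean zero is a finite sum of such functions $a_1$, and the mean can be adjusted with any $w^1$ of non-zero integral. This proves the claim.

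Choose $w^1$ with $n_-+n_+=-n$ and set $w=w^0+w^1$. By Lemma \ref{unif}, $(\pi_g^*w)_0-z=\mc O(r^{-1-\kappa})$ for some $\kappa>0$.
\end{proof}

\subsection{The exact solution}
Let $\Omega=\{1/8<r<8\}$ in $(r,y,\psi)$-space. We denote by $L^2H^{-1}(\Omega)$ the space of distributions that are $L^2$ in $(r,y)$ with values in $H^{-1}(\R/2\pi\Z)$.

\begin{proposition}\label{existence}
There is $W\in\mc D'(SM)$ such that
\[
XW=0,\qquad W_k=0\ \text{ for }k<0,\qquad W_0=z,
\]
and such that $T_\eps:=\eps^{1/\beta}\delta_\eps^*W$ is bounded in $L^2H^{-1}(\Omega)$ as $\eps\to0$.
\end{proposition}
\begin{proof}
Let $h=z-(\pi_g^*w)_0\in L^2(M)$. For $u\in C_c^\infty(SM)$, \eqref{pestov} gives $|\langle Xu,h\rangle|\leq\|h\|\,\|VXu\|$. By the Hahn--Banach theorem there is $U\in L^2(SM)$ with $\langle Xu,h\rangle=\langle VXu,U\rangle$ for all such $u$. This means that $X(h+VU)=0$. Thus
\[
\til W=\pi_g^*w+h+VU
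\]
satisfies $X\til W=0$ and $\til W_0=z$. Set $W=\sum_{j\geq0}\til W_{2j}$. Then $XW=X_-z=0$.

By Lemma \ref{momentum}, $\pi_g^*w=\mc O(r^{1/\beta})$, while $\delta_\eps^*h$ and $\delta_\eps^*U$ are $\mc O(\eps)$ in $L^2(\Omega)$. Projections onto sets of Fourier modes have norm at most $1$ on $L^2H^{-1}$, so the bound follows.
\end{proof}

\section{Determination of the metric from $S_g$}

Let $g,g'$ be as in Theorem \ref{main}. By Theorem \ref{twist}, $g'$ is also a non-trapping metric without conjugate points on a plane. We identify the two spaces of geodesics through $(y_-,\eta_-)$. Until the final proof we assume $\beta>1$.

Since $XW=0$, we have $W=\pi_g^*\omega$ for some $\omega\in\mc D'(\mc G)$. Define
\[
W':=\pi_{g'}^*\omega\in\mc D'(SM') .
\]
This is a first integral of the geodesic flow of $g'$. Functions on the two ends will be compared through the coordinates $(r,y,\psi)$.

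\subsection{Comparison at infinity}
The first lemma says, uniformly in the scale, that $W$ can only be singular at strictly positive vertical frequencies. The bracket denotes the bilinear pairing defined by the Liouville measure of $g_\eps$, whose density does not depend on $\psi$.

\begin{lemma}\label{oscillatory}
Let $a$ and $\theta$ range over bounded subsets of $C^\infty$ on a coordinate patch of $\Omega$. Assume that $\theta$ is real, that $a$ is supported in a fixed compact subset of the patch, and that $|d\theta|\geq1/2$ on ${\rm supp}\,a$. There is $c_1>0$ such that, if $V\theta\geq-c_1$ on ${\rm supp}\,a$, then
\[
|\langle T_\eps,ae^{i\Lambda\theta}\rangle|\leq C_N\Lambda^{-N}
\]
for all $N$, all $\Lambda\geq1$ and all small $\eps$, with $C_N$ independent of $a,\theta,\eps$.
\end{lemma}
\begin{proof}
Write $X,X_\perp,\varphi_t$ for the objects associated with $g_\eps$, which depend smoothly on $\eps$. The pairing is $\mc O(\Lambda)$ by Proposition \ref{existence}. There is $c_0>0$ such that, at each point of ${\rm supp}\,a$, one of $|X\theta|,|X_\perp\theta|,|V\theta|$ is at least $2c_0$. Take $c_1<c_0$. After a fixed partition of unity, we are in one of three cases on the whole of ${\rm supp}\,a$.

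Suppose $|X\theta|\geq c_0$. Since $XT_\eps=0$, each integration by parts with $X$ gains a factor $\Lambda^{-1}$.

Suppose $V\theta\geq c_0$. The distribution $T_\eps$ only pairs with the modes $k\leq0$ of $ae^{i\Lambda\theta}$. These are $\mc O((\Lambda+|k|)^{-N})$, by integration by parts in $\psi$.

Suppose finally that $X_\perp\theta$ has constant sign and $|X_\perp\theta|\geq c_0$. By invariance, for small $t$ we may replace $(a,\theta)$ by $(a\circ\varphi_{-t},\theta\circ\varphi_{-t})$. Moreover
\[
V(\theta\circ\varphi_{-t})\circ\varphi_t=V\theta+tX_\perp\theta+\mc O(t^2).
\]
Fix a small $t_0>0$, take $t=\pm t_0$ with the sign of $X_\perp\theta$, and require $c_1\leq c_0t_0/4$. The right side is then at least $c_0t_0/4$, and the argument of the second case applies.
\end{proof}

\begin{proposition}\label{comparison}
Near infinity $\Pi_{\leq0}W'$ is smooth, and $\Pi_{\leq0}W'-z\in S^{1/\beta-1}$.
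\end{proposition}
\begin{proof}
Let $T'_\eps=\eps^{1/\beta}\delta_\eps^*W'$. Since $S_g=S_{g'}$, geodesics of $g$ and $g'$ with the same outgoing limit also have the same incoming limit. Lemma \ref{matching} therefore gives
\[
T'_\eps=T_\eps\circ\Phi_\eps^\pm\quad\text{near }U_\pm .
\]
Let $\chi(r)$ be supported in $(1/2,3)$ and equal to $1$ on $[1,2]$. Write $\chi=\sum_j\chi_j$, where each $\chi_j$ is supported in a coordinate patch contained in $U_+$ or in $U_-$. Denote the corresponding family of diffeomorphisms by $\Phi^j$.

We expand $\chi(T'_\eps-T_\eps)$ in Fourier series in $(r,y,\psi)$, with $r$ periodized. Consider a frequency $(\xi,k)$ with $k\leq0$ and length $\Lambda\geq1$. Put $\theta=-(\xi\cdot(r,y)+k\psi)/\Lambda$, so that $V\theta\geq0$. Up to a fixed normalization, the Fourier coefficient is
\[
\sum_j\int_0^\eps\pl_t\int(T_\eps\circ\Phi^j_t)\,\chi_je^{i\Lambda\theta}\,dr\,dy\,d\psi\;dt .
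\]
Change variables by $\Phi^j_t$ and then differentiate in $t$. Each integrand in $t$ takes the form
\[
\Lambda\,\langle T_\eps,a_te^{i\Lambda\theta_t}\rangle,\qquad \theta_t=\theta\circ(\Phi^j_t)^{-1},
\]
where $a_t$ and $\theta_t$ are bounded in $C^\infty$ and $V\theta_t\geq-C\eps$. By Lemma \ref{oscillatory}, the coefficient is $\mc O(\eps\Lambda^{-N})$ for every $N$. The same formula shows that the finitely many coefficients with $\Lambda<1$ are $\mc O(\eps)$.

Hence $\Pi_{\leq0}(T'_\eps-T_\eps)=\mc O(\eps)$ in $C^\infty(\{1\leq r\leq2\})$. Since $\Pi_{\leq0}W=z$, this is the claim.
\end{proof}

\subsection{The conformal structure}

\begin{proposition}\label{conformal}
The function $z':=W_0'$ is a biholomorphism $(M',g')\to\C$, and $z'-z\in S^{1/\beta-1}$.
\end{proposition}
\begin{proof}
In this proof $X,V,K,Q$ refer to $g'$. We first show that $\Pi_{\leq0}W'$ is smooth on all of $SM'$.

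Since $XW'=0$, the wavefront set of $W'$ lies in the annihilator of $X$ and is invariant under the flow \cite[Ch.~8]{Ho}. Let $\Xi\in{\rm WF}(W')$, and let $B(t)$ be the value on $V$ of the covector obtained by transporting $\Xi$ for time $t$. The structure equations give $B''+KB=0$, and $B\not\equiv0$ because $\Xi\neq0$.

Near infinity the negative modes of $W'$ sum to a smooth function, so $B(t)\geq0$ for large $|t|$. As there are no conjugate points, $B$ has at most one zero, and it would change sign there. Thus $B>0$ everywhere, and ${\rm WF}(W')\subset\{\Xi(V)>0\}$. After localization in the base, the Fourier coefficients of $W'$ therefore decay rapidly in the cone $k\leq0$. This proves that $\Pi_{\leq0}W'$ is smooth.

Let $u=\sum_{j<0}W'_{2j}$ and $\alpha=1-1/\beta>0$. Then $u$ is smooth, and $u\in S^{-\alpha}$ by Proposition \ref{comparison}. From $XW'=0$ we get
\[
Xu=f:=-X_-z',\qquad Vf=-if,\qquad f\in S^{-\alpha-1}.
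\]
Let $\chi\in C_c^\infty(\R)$ equal $1$ near $0$, and set $u_R=\chi(r/R)u$. Then $Xu_R=\chi(r/R)f+e_R$, where $e_R$ and $Ve_R$ are $\mc O(R^{-\alpha-1})$ and supported where $r$ is comparable to $R$. Since $|Vf|=|f|$, the Pestov identity \eqref{pestov} gives
\[
Q(Vu_R)=\|VXu_R\|^2-\|Xu_R\|^2=\mc O(R^{-2\alpha}).
\]
By the Cauchy--Schwarz inequality for the non-negative form $Q$, we deduce that $Q(Vu,\phi)=0$ for every $\phi\in C_c^\infty(SM')$. That is, $(X^2+K)Vu=0$.

Along each geodesic, $Vu$ is thus a solution of the Jacobi equation tending to $0$ at infinity. As $\int|tK|\,dt<\infty$, it vanishes. Hence $u=0$ and $f=0$, so $z'$ is holomorphic. By Proposition \ref{comparison}, $z'-z\in S^{1/\beta-1}$. In particular $z'=r^{1/\beta}e^{iy/\beta}(1+o(1))$ is proper of degree one, so it is a biholomorphism.
\end{proof}

Define the conformal diffeomorphism $\iota=(z')^{-1}\circ z:M\to M'$, and write
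\[
\til g:=\iota^*g'=e^{2\la}g .
\]

\begin{lemma}\label{decay}
If $(r',y')$ are the coordinates on the end of $M'$, then
\begin{equation}\label{displacement}
A:=r'\circ\iota-r\in S^0,\qquad y'\circ\iota-y\in S^{-1},
\end{equation}
and the same holds for $\iota^{-1}$. Moreover $\la=\mc O(r^{-1-\kappa})$ for some $\kappa\in(0,1)$.
\end{lemma}
\begin{proof}
The functions $\eps^{1/\beta}\delta_\eps^*z$ are holomorphic for $g_\eps$. They converge locally uniformly, hence in $C^\infty$, to the diffeomorphism $r^{1/\beta}e^{iy/\beta}$. They differ from $\eps^{1/\beta}\delta_\eps^*z'$ by $\mc O(\eps)$ in $C^\infty$. By the inverse function theorem, $\delta_\eps^{-1}\iota\,\delta_\eps={\rm Id}+\mc O(\eps)$ in $C^\infty$ on compact sets. This gives \eqref{displacement} and $\la\in S^{-1}$.

Both curvatures are $\mc O(r^{-4})$, so $\Delta_g\la=\mc O(r^{-4})$. In the coordinate $\xi=1/z$ this reads $\pl\bar\pl\la=\mc O(|\xi|^{2\beta-2})$. As $\la$ is bounded, it is $C^1$ across $\xi=0$. Applying \eqref{dbar} to $\pl\la$ shows that
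\[
\la={\rm Re}\,p(\xi)+\mc O(|\xi|^a)
\]
for a holomorphic polynomial $p$ and some $a>\beta$. Since $\la=\mc O(|\xi|^\beta)$, we obtain
\[
\la={\rm Re}(c_\ast z^{-\beta})+\mc O(r^{-1-\kappa}),
\]
where $c_\ast=0$ unless $\beta$ is an integer.

Finally, $r'\circ\iota$ has unit gradient for $\til g$, which means that
\begin{equation}\label{eikonal}
2\pl_rA+|dA|_g^2=e^{2\la}-1 .
\end{equation}
Thus $\pl_rA=\la+\mc O(r^{-2})$. For integer $\beta$ we have $z^{-\beta}=r^{-1}e^{-iy}(1+o(1))$. If $c_\ast\neq0$, then $A$ would be unbounded along some ray, contrary to \eqref{displacement}.
\end{proof}

\subsection{The conformal factor}

\begin{proposition}\label{factor}
One has $\la=0$.
\end{proposition}
\begin{proof}
Let $\gamma\in\mc G$, and let $\til\gamma$ be the preimage under $\iota$ of the $g'$-geodesic with the same incoming limit. It is a geodesic of $\til g$. By $S_g=S_{g'}$, \eqref{ends} and \eqref{displacement}, the ends of both curves are graphs with
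\[
y=y_\pm+\mc O(1/r),\qquad dy/dr=\mc O(r^{-2}),
\]
for the same $y_\pm$.

Let $\gamma_R$ and $\til\gamma_R$ be their parts in $\{r\leq R\}$. We can modify either curve in $\{R/2\leq r\leq R\}$ so that it has the endpoints of the other, keeping $dy/dr=\mc O(R^{-2})$. Before and after this modification, each of the two pieces concerned has length $R/2+o(1)$ for both metrics, by Lemma \ref{decay}. In a complete plane without conjugate points all geodesics minimize. Therefore
\[
\ell_{\til g}(\til\gamma_R)\leq\ell_{\til g}(\gamma_R)+o(1),\qquad \ell_g(\gamma_R)\leq\ell_g(\til\gamma_R)+o(1).
\]
Adding these inequalities and letting $R\to\infty$ gives
\begin{equation}\label{lengths}
\int_\gamma(e^\la-1)\,ds_g+\int_{\til\gamma}(e^{-\la}-1)\,ds_{\til g}\geq0 .
\end{equation}

Let $\chi\geq0$ be smooth and even, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $\omega_R(x)$ and $\til\omega_R(x)$ be the integrals of $\chi(\eta_-/R)$ over the unit circles $S_xM$ and $S_{\iota(x)}M'$. By Lemma \ref{momentum} and \eqref{displacement}, for large $R$ both equal $2\pi$ on $\{r\leq R/2\}$. On $\{r\geq R/2\}$, both integrands are supported in a set of angles of measure $\mc O(R/r)$, and they differ from $\chi(r\sin\psi/R)$ by $\mc O(1/R)$. Hence
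\begin{equation}\label{weights}
\omega_R,\ \til\omega_R=\mc O(R/r),\qquad \omega_R-\til\omega_R=\mc O(1/r),
\end{equation}
uniformly in $R$.

Integrate \eqref{lengths} against $\chi(\eta_-/R)\,dy_-d\eta_-$ and use \eqref{santalo} for each metric. The integrals converge absolutely by \eqref{weights}. Since
\[
(e^{-\la}-1)e^{2\la}=-(e^\la-1)-(e^\la-1)^2,
\]
we get
\[
\int_M(e^\la-1)^2\,\til\omega_R\,d{\rm vol}_g\leq\int_M(e^\la-1)(\omega_R-\til\omega_R)\,d{\rm vol}_g\leq C\int_{R/2}^\infty r^{-2-\kappa}\,r\,dr .
\]
The right side tends to $0$, while $\til\omega_R\to2\pi$ pointwise. Fatou's lemma gives $\la=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{BE}, $\beta\geq1$. If $\beta>1$, we have constructed an isometry $\iota:M\to M'$ satisfying \eqref{displacement}. If $\beta=1$, both planes are flat. Then $g=g^\flat$ on the end, and $\zeta=re^{iy}+c(y)$ extends to an isometry $M\to\C$. The same holds for $g'$, and $\iota=(\zeta')^{-1}\circ\zeta$ is again an isometry satisfying \eqref{displacement}.

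It remains to prove that $\iota$ is smooth up to the boundary. By \eqref{eikonal} with $\la=0$, we have $\pl_rA\in S^{-2}$, so $A$ tends to a smooth function $A_\infty(y)$. By \cite[Lemma 2.2]{GLT}, there is a smooth boundary defining function $\hat\rho=\rho-A_\infty\rho^2+\mc O(\rho^3)$ such that $\hat r=1/\hat\rho$ has unit gradient near infinity. The same lemma provides smooth collar coordinates $(\hat\rho,\hat y)$, where $\hat y$ is constant on the gradient lines of $\hat r$ and equals $y$ on $\pl\bbar M$.

The function $r'\circ\iota-\hat r$ tends to $0$ at infinity. It is annihilated by $\nabla(r'\circ\iota)+\nabla\hat r$, whose integral curves go to infinity, so it vanishes near infinity. Consequently $y'\circ\iota$ is constant on the gradient lines of $\hat r$, and \eqref{displacement} gives $y'\circ\iota=\hat y$. Thus $\iota$ is the identity map in the coordinates $(\hat\rho,\hat y)$ and $(1/r',y')$, which completes the proof.
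\end{proof}

\begin{thebibliography}{GGSU}
\bibitem[AIM]{AIM} K. Astala, T. Iwaniec, G. Martin, \emph{Elliptic partial differential equations and quasiconformal mappings in the plane}, Princeton Univ. Press, 2009.
\bibitem[BE]{BE} V. Bangert, P. Emmerich, \emph{Area growth and rigidity of surfaces without conjugate points}, J. Differential Geom. 94 (2013), 367--385.
\bibitem[BLP]{BLP} J. Bohr, T. Lefeuvre, G. P. Paternain, \emph{Invariant distributions and the transport twistor space of closed surfaces}, arXiv:2301.07391.
\bibitem[Cr]{Cr} C. B. Croke, \emph{Rigidity and the distance between boundary points}, J. Differential Geom. 33 (1991), 445--464.
\bibitem[GGSU]{GGSU} C. R. Graham, C. Guillarmou, P. Stefanov, G. Uhlmann, \emph{X-ray transform and boundary rigidity for asymptotically hyperbolic manifolds}, Ann. Inst. Fourier 69 (2019).
\bibitem[GLT]{GLT} C. Guillarmou, M. Lassas, L. Tzou, \emph{X-ray transform in asymptotically conic spaces}, arXiv:1910.09631.
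\bibitem[GLP]{GLP} C. Guillarmou, T. Lefeuvre, G. P. Paternain, \emph{Marked length spectrum rigidity for Anosov surfaces}, arXiv:2303.12007.
\bibitem[GMT]{GMT} C. Guillarmou, M. Mazzucchelli, L. Tzou, \emph{Asymptotically Euclidean metrics without conjugate points are flat}, arXiv:1909.01488.
\bibitem[H\"o]{Ho} L. H\"ormander, \emph{The analysis of linear partial differential operators I}, Springer, 1983.
\bibitem[JV]{JV} Q. Jia, A. Vasy, \emph{The tensorial X-ray transform on asymptotically conic spaces}, Inverse Probl. Imaging 18 (2024).
\bibitem[Le]{Le} T. Lefeuvre, \emph{Boundary rigidity of negatively-curved asymptotically hyperbolic surfaces}, Comment. Math. Helv. 95 (2020).
\bibitem[LRS]{LRS} J. Lehtonen, J. Railo, M. Salo, \emph{Tensor tomography on Cartan--Hadamard manifolds}, Inverse Problems 34 (2018).
\bibitem[Loc]{Loc} \emph{Local and global lens rigidity and tensor tomography on Riemannian surfaces}, preprint, arXiv:2612.40316.
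\bibitem[Mu]{Mu} R. G. Mukhometov, \emph{On a problem of reconstructing Riemannian metrics}, Siberian Math. J. 22 (1981).
\bibitem[PSU1]{PSU} G. P. Paternain, M. Salo, G. Uhlmann, \emph{Spectral rigidity and invariant distributions on Anosov surfaces}, J. Differential Geom. 98 (2014), 147--181.
\bibitem[PSU2]{PSUbook} G. P. Paternain, M. Salo, G. Uhlmann, \emph{Geometric inverse problems, with emphasis on two dimensions}, Cambridge Univ. Press, 2023.
\bibitem[PU]{PU} L. Pestov, G. Uhlmann, \emph{Two dimensional compact simple Riemannian manifolds are boundary distance rigid}, Ann. of Math. 161 (2005), 1093--1110.
\bibitem[VZ]{VZ} A. Vasy, E. Zachos, \emph{The X-ray transform on asymptotically conic spaces}, arXiv:2204.11706.
\bibitem[We]{We} H. Wen, \emph{Simple Riemannian surfaces are scattering rigid}, Geom. Topol. 19 (2015).
\end{thebibliography}
\end{document}
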